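\documentclass[10pt,oneside]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}
\newtheorem*{example*}{Example}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\fr}[1]{\mathfrak{#1}}
\newcommand{\bb}[1]{\mathbf{#1}}
\newcommand{\cl}[1]{\mathcal{#1}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title[Duality and multiplicities for symmetric subgroups]{Duality and sharp multiplicity bounds for representations distinguished by symmetric subgroups}
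\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be the group of real points of a connected reductive group, $\theta$ an involution of $G$, and $\pi$ an irreducible representation distinguished by $H=G^{\theta}$. We prove:

\noindent 1) If the infinitesimal character of $\pi$ is regular, then $\tilde{\pi}\simeq\pi^{\theta}$.

\noindent 2) If $\theta$ is quasi-split over $\C$, then $\pi$ and $\tilde{\pi}^{\theta}$ lie in the same $L$-packet, whatever the infinitesimal character.

\noindent 3) If $G$ is complex, then $\dim(\pi^{*})^{H}$ is at most the number of \emph{open} orbits of a Borel subgroup on $G/H$, and this bound is attained.

The first two statements establish the Archimedean Lapid--Prasad conjecture in these cases. The third comes from an exact multiplicity formula for the standard modules of Galois pairs.
\end{abstract}

\maketitle
\begin{small}\tableofcontents\end{small}

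\section{Introduction}

Fix a connected reductive $\R$-group $\underline{G}$ with an $\R$-involution $\theta$. Put $G=\underline{G}(\R)$ and let $H$ be an open subgroup of $G^{\theta}$. By a representation of $G$ we always mean a Casselman--Wallach representation. We write $\pi^{*}$ for the continuous dual of $\pi$, $\tilde{\pi}$ for its contragredient, and $\pi^{\theta}=\pi\circ\theta$. An irreducible $\pi$ occurs in $C^{\infty}(G/H)$ exactly when it is \emph{$H$-distinguished}, that is, when $(\pi^{*})^{H}\neq0$. This paper concerns two problems:
\begin{enumerate}
\item What symmetry does distinction force on $\pi$?
\item How large can $\dim(\pi^{*})^{H}$ be?
\end{enumerate}
The expected answer to the first is the Archimedean case of a conjecture of Lapid and Prasad, see \cite[Conjecture 1.2]{Gla18} and \cite{Pra}.

\begin{conjecture}\label{conj}
If $\pi$ is irreducible and $G^{\theta}$-distinguished, then $\pi$ and $\tilde{\pi}^{\theta}$ belong to the same $L$-packet.
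\end{conjecture}

Our starting point is the following result on \emph{Galois pairs}, where $G$ is a complex group and $G^{\theta}$ is a real form of it.

\begin{thm*}[{Glazer, \cite[Theorem 1.3]{Gla18}}]
Let $(G,H)$ be a Galois pair and $B$ a Borel subgroup of $G$. Every irreducible $H$-distinguished $\pi$ satisfies $\tilde{\pi}\simeq\pi^{\theta}$ and $\dim(\pi^{*})^{H}\leq|B\backslash G/H|$.
\end{thm*}

Holomorphic involutions of complex groups were settled recently by Li, Xiao and Yu \cite{LXY26} and by Ge \cite{Ge26}, whose work gives the Gelfand--Kazhdan property and multiplicity one. For complex groups, what remains is therefore the second problem in the presence of Galois factors.

Less is known when $G$ is not complex. Conjecture \ref{conj} holds for pairs to which the Gelfand--Kazhdan criterion applies (see \cite{AG09}), and linear periods on inner forms of $\GL_{n}$ are studied by Suzuki and Tamori in \cite[Appendix D]{ALMSY}. By \cite{Ada14,AV16} the conjecture is automatic when $\theta$ differs from a Chevalley involution by an inner automorphism. We know of no earlier result for general real pairs. Over finite fields an analogue was proved by Dagan \cite{Dag26}, and over $p$-adic fields some supercuspidal cases are due to Zhang \cite{Zha20}.

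As for the second problem, finiteness is due to van den Ban \cite{Ban87}, and general bounds appear in \cite{KO13,KS16,AGM16}. The Galois pairs $(\GL_{n}(\C),\mathrm{U}(p,q))$ and $(\GL_{n}(\C),\GL_{n}(\R))$ are examined in \cite[Appendix B]{FLO12} and \cite{PWZ}.

\subsection{Main results}

We call $\theta$ \emph{quasi-split} if it carries some Borel subgroup of $\underline{G}(\C)$ to an opposite one. This puts no condition on the real form. It holds for Galois pairs, and for instance for all real forms of $(\GL_{p+q},\GL_{p}\times\GL_{q})$ with $|p-q|\leq1$. Let $(\underline{G}^{\theta})^{0}$ denote the Zariski identity component. Our first theorem extends the first half of Glazer's theorem to real groups.

\begin{thm}\label{thmA}
Suppose that $H\supseteq(\underline{G}^{\theta})^{0}(\R)$, and let $\pi$ be irreducible and $H$-distinguished.

a) If the infinitesimal character of $\pi$ is regular, then $\tilde{\pi}\simeq\pi^{\theta}$.

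b) If $\theta$ is quasi-split, then $\pi$ and $\tilde{\pi}^{\theta}$ belong to the same $L$-packet.
\end{thm}

Part a) applies to every real symmetric pair, and its conclusion is stronger than that of Conjecture \ref{conj}.

\begin{rem*}
Some hypothesis on $H$ is needed. For real $t\neq0$, the representation of $\GL_{2}(\R)$ induced from $|\cdot|^{it}\otimes\mathrm{sgn}|\cdot|^{-it}$ is not self-dual. Integration over an open orbit shows that it is distinguished by the positive diagonal matrices.
\end{rem*}

We do not prove Conjecture \ref{conj} in full. For absolutely almost simple groups, the cases that we leave untreated lie in four families.

\begin{cor}\label{corA}
Let $\underline{G}$ be absolutely almost simple. Then Conjecture \ref{conj} holds, except possibly when the infinitesimal character of $\pi$ is singular and the complexified pair of Lie algebras is one of the following:
\begin{itemize}
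\item $(\fr{sl}_{p+q},\fr{s}(\fr{gl}_{p}\oplus\fr{gl}_{q}))$ with $p-q\geq2$;
\item $(\fr{so}_{p+q},\fr{so}_{p}\oplus\fr{so}_{q})$ with $p-q\in\{6,10,14,\dots\}$;
\item $(\fr{so}_{2n},\fr{gl}_{n})$ with $n\geq5$ odd;
\item $(\fr{e}_{6},\fr{so}_{10}\oplus\C)$.
\end{itemize}
\end{cor}

The second theorem replaces $|B\backslash G/H|$ by the best possible constant, for an arbitrary involution of a complex group.

\begin{thm}\label{thmB}
Let $G$ be a connected complex reductive group, $\theta$ any involution of $G$ as a real algebraic group, and $H$ any open subgroup of $G^{\theta}$. Then
\[
\max_{\pi\text{ irreducible}}\dim(\pi^{*})^{H}=\#\{\text{open }B\text{-orbits on }G/H\}.
\]
\end{thm}

For the factors on which $\theta$ is holomorphic we quote \cite{LXY26,Ge26}. The new case is that of Galois pairs, where we prove an exact formula. Let $T\subseteq B$ be a maximal torus and $\fr{a}$ the Lie algebra of its split part. A character $\chi$ of $T$, extended to $B$, is \emph{dominant} if $\re d\chi|_{\fr{a}}$ is dominant. We call it \emph{adapted} if moreover the roots $\alpha$ with $\chi\circ\alpha^{\vee}=1$ are the roots of the Levi factor of a parabolic subgroup $P_{\chi}\supseteq B$. Every character has an adapted Weyl conjugate. Put $I(\chi)=\Ind_{B}^{G}(\chi)$, with normalized induction. For $x=gH$ and a character $\eta$ of $H$, put $H_{x}=gHg^{-1}$ and $\eta_{x}(h)=\eta(g^{-1}hg)$.

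\begin{thm}\label{thmC}
Let $(G,H)$ be a Galois pair, $\eta$ a character of $H/H^{0}$, and $\chi$ an adapted character. Then $\dim\Hom_{H}(I(\chi),\eta)$ is equal to the number of orbits $Bx\subseteq G/H$ such that
\[
\chi=\eta_{x}\text{ on }B\cap H_{x},\qquad Bx\text{ is open in }P_{\chi}x.
\]
\end{thm}

This computes the multiplicity of every irreducible principal series representation, and so of every irreducible tempered representation.

\begin{example*}
For $(\GL_{n}(\C),\mathrm{U}(p,q))$, the $B$-orbits correspond to involutions $w\in S_{n}$ with a sign on each fixed point, the signs adding up to $p-q$. Let $\chi=(\chi_{1},\dots,\chi_{n})$. The two conditions say that $\chi_{w(i)}(z)=\chi_{i}(\bar{z})$, and that $w$ is increasing on each block of equal characters. Thus the multiplicity vanishes unless the multiset $\{\chi_{i}\}$ is stable under $z\mapsto\bar{z}$. If it is stable, with $r$ invariant members and $n=r+2s$, the multiplicity is $\binom{r}{p-s}$. The maximum is $\binom{n}{p}$, while $|B\backslash G/H|=\sum_{s}n!/(2^{s}s!\,(p-s)!\,(q-s)!)$.
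\end{example*}

\subsection{Structure of the paper}

The argument of \cite{Gla18} rests on an identity between modular characters that fails for most real pairs. For Theorem \ref{thmA} we use instead the orbits of the complexified maximal compact subgroup $\bb{K}$ on a partial flag variety $X$. Let $V$ be the Harish-Chandra module of $\pi$. There are three steps.

\begin{thm*}[Step 1, Theorem \ref{step1}]
There is a nonzero equivariant map from $V$ to the distribution sections of a line bundle on a real form of $X$, whose parameter has dominant real part.
\end{thm*}

\begin{thm*}[Step 2, Theorem \ref{step2}]
$V$ embeds in a module attached to a single $\bb{K}$-orbit on $X$ and to a character of the stabilizer satisfying an $H$-invariance condition.
\end{thm*}

\begin{thm*}[Step 3, Theorem \ref{step3}]
$\tilde{V}^{\theta}$ embeds in the same module.
\end{thm*}

Theorem \ref{thmA} then follows from what is known about the socle of this module. The method of Steps 1 and 2 was created for the discrete series of $G/H$ by Flensted-Jensen \cite{FJ80} and Oshima and Matsuki \cite{OM84}, and was recast in terms of $\cl{D}$-modules by Bien \cite{Bie90}. We give proofs because we need to keep track of component groups. Step 3 uses the real Chevalley involution of Adams \cite{Ada14}.

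Section 2 collects the quoted results. Sections 3--5 contain the three steps. Sections 6--8 are independent of Sections 3--5 and prove Theorems \ref{thmB} and \ref{thmC}. There we start from the positivity argument of \cite{Gla18}, group the $B$-orbits into $P_{\chi}$-orbits, and bound the contribution of each group by invariant theory. The matching lower bound uses Bernstein's meromorphic continuation, in the manner of \cite{GSS15}.

\section{Preliminaries}

\subsection{Basic notation}

For a Lie group $S$ with Lie algebra $\fr{s}$, we write $S^{0}$ for the identity component and $\delta_{S}(s)=|\det_{\R}\Ad(s)|_{\fr{s}}|$. Schwartz sections of a bundle $E$ on a Nash manifold $M$ are denoted by $\cl{S}(M,E)$, and distribution sections by $C^{-\infty}(M,E)$. The complexified conormal bundle of $M'\subseteq M$ is $CN_{M'}^{M}$. Homomorphisms between Fr\'echet representations are continuous.

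\subsection{Tools from the theory of distributions}

In the next proposition a unimodular linear Nash group $H$ acts on $M$, the bundle $E$ is equivariant and tempered, and $\eta$ is a character of $H$ of finite order. See \cite[Section 2.5]{AG09} and \cite[Appendix B]{FLO12}, and \cite{CS21} for tempered bundles.

\begin{prop}\label{tools}
a) If $M=\bigsqcup M_{i}$ is a finite stratification by invariant Nash submanifolds, then
\[
\dim\Hom_{H}(\cl{S}(M,E),\eta)\leq\sum_{i}\sum_{k\geq0}\dim\Hom_{H}\bigl(\cl{S}(M_{i},E\otimes\Sym^{k}CN_{M_{i}}^{M}),\eta\bigr).
\]

b) (Frobenius descent) If $M\to S\backslash H$ is an equivariant Nash map with fibre $M_{0}$ over the base point, then $\Hom_{H}(\cl{S}(M,E),\eta)\simeq\Hom_{S}(\cl{S}(M_{0},E),\eta\delta_{S})$.
\end{prop}

\begin{thm}[\cite{Ber72}, see also \cite{GSS15}]\label{bernstein}
Let $m$ be a holonomic tempered measure on a smooth real affine variety and let $p\geq0$ be a polynomial. Then $p^{s}m$, defined for $\re s\gg0$, extends to a meromorphic family of tempered distributions parametrized by $s\in\C$.
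\end{thm}

\subsection{Tools from representation theory}

Let $G^{d}$ be the group of real points of a connected reductive group, with maximal compact subgroup $K^{d}$ and minimal parabolic subgroup $P^{d}=M^{d}A^{d}N^{d}$. Let $\rho_{P}$ be the half sum of the roots of $\fr{a}^{d}$ in $\fr{n}^{d}$, with multiplicities. For $\mu\in(\fr{a}^{d})_{\C}^{*}$, let $\cl{L}_{\mu}$ be the line bundle on $G^{d}/P^{d}$ whose sections satisfy $F(gman)=a^{\mu-\rho_{P}}F(g)$. The following is the distribution form \cite{OS80,BS87} of the Helgason conjecture, proved in \cite{KKMOOT}.

\begin{thm}\label{poisson}
Fix a character of the algebra of invariant differential operators on $G^{d}/K^{d}$. There is $\mu$ with dominant real part such that the Poisson transform $F\mapsto\int_{K^{d}}F(gk)\,dk$ is a $G^{d}$-equivariant bijection from $C^{-\infty}(G^{d}/P^{d},\cl{L}_{\mu})$ onto the space of joint eigenfunctions for this character that grow at most exponentially.
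\end{thm}

\begin{thm}[Adams \cite{Ada14}]\label{adams}
There is an $\R$-automorphism $C$ of $\underline{G}$ such that $C(g)$ is $G$-conjugate to $g^{-1}$ for every semisimple $g\in G$. It satisfies $\pi\circ C\simeq\tilde{\pi}$ for every irreducible $\pi$.
\end{thm}

Now put $\bb{G}=\underline{G}(\C)$, with Lie algebra $\fr{g}$, and let $\bb{K}\subseteq\bb{G}$ be the complexification of a maximal compact subgroup of $G$. Let $\bb{P}$ be a parabolic subgroup, $\rho_{P}$ half the trace of $\mathrm{Lie}(\bb{P})$ on its nilradical, and $\mu$ a character of $\mathrm{Lie}(\bb{P})$. We denote by $\cl{D}_{\mu}$ the sheaf of algebraic twisted differential operators on $\bb{G}/\bb{P}$ that acts on local solutions $F$ on $\bb{G}$ of
\[
R_{Y}F=(\mu-\rho_{P})(Y)F,\qquad Y\in\mathrm{Lie}(\bb{P}),
\]
where $R$ is right differentiation. The group $\bb{K}$ has finitely many orbits on $\bb{G}/\bb{P}$. Hence coherent $\bb{K}$-equivariant $\cl{D}_{\mu}$-modules are holonomic and have finite length.

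\begin{thm}\label{BB}
Let $\bb{P}=\bb{B}$ be a Borel subgroup and call its roots positive. Let $\lambda$ be a character of $\mathrm{Lie}(\bb{B})$.

a) The infinitesimal character by which $U(\fr{g})$ acts on sections of $\cl{D}_{\lambda}$-modules is regular if and only if $\lambda$ is. If $\langle\lambda,\beta^{\vee}\rangle\notin\{0,-1,-2,\dots\}$ for all $\beta>0$, then $\Gamma$ is an equivalence from $\bb{K}$-equivariant quasi-coherent $\cl{D}_{\lambda}$-modules to $(\fr{g},\bb{K})$-modules with this infinitesimal character.

b) Suppose that $\re\langle\lambda,\beta^{\vee}\rangle\geq0$ for all $\beta>0$. Let $\cl{J}$ be a standard $\cl{D}_{\lambda}$-module, that is, the direct image of an irreducible equivariant twisted connection on a $\bb{K}$-orbit. Then all irreducible submodules of $\Gamma(\cl{J})$ belong to one $L$-packet.
\end{thm}

Part a) is the theorem of Beilinson and Bernstein \cite{BB81}. Part b) is also known, and is explained in Appendix \ref{app}.

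\section{Passing to the dual Riemannian symmetric space}

In Sections 3--5 we are in the setting of Theorem \ref{thmA}. Put $\bb{H}=(\bb{G}^{\theta})^{0}$. Shrinking $H$ preserves distinction, so we may assume that $H=G\cap\bb{H}$.

Let $\sigma$ be the conjugation of $\bb{G}$ with fixed group $G$. Choose a compact conjugation $\sigma_{c}$ commuting with $\sigma$ and $\theta$, and put $\tau=\sigma\sigma_{c}$. Then $K=G^{\tau}$ is a maximal compact subgroup of $G$, with complexification $\bb{K}=\bb{G}^{\tau}$. Write
\[
\mathrm{Lie}(G)=\fr{k}_{0}\oplus\fr{s}_{0}=\fr{h}_{0}\oplus\fr{q}_{0}
\]
for the decompositions under $\tau$ and $\theta$, and drop the subscript for complexifications. Define $\sigma_{d}=\theta\sigma_{c}$ and $G^{d}=\bb{G}^{\sigma_{d}}$, so that
\[
\fr{g}^{d}=(\fr{k}_{0}\cap\fr{h}_{0})\oplus i(\fr{k}_{0}\cap\fr{q}_{0})\oplus i(\fr{s}_{0}\cap\fr{h}_{0})\oplus(\fr{s}_{0}\cap\fr{q}_{0}).
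\]
On $G^{d}$ the involution $\theta$ is a Cartan involution. Let $K^{d}$ be its fixed group. The group
\[
H^{d}=(K\cap H)\exp\bigl(i(\fr{k}_{0}\cap\fr{q}_{0})\bigr)
\]
is open in $G^{d}\cap\bb{K}$, and its Lie algebra $\fr{h}^{d}$ is a real form of $\fr{k}$. As a subgroup of $\bb{K}$, it acts on the Harish-Chandra module $V$ of $\pi$.

\begin{thm}\label{step1}
There exist $\mu$ with dominant real part and a nonzero $(\fr{g},H^{d})$-equivariant map
\[
\beta:V\longrightarrow C^{-\infty}(G^{d}/P^{d},\cl{L}_{\mu}).
\]
\end{thm}

\begin{proof}
The algebra $U(\fr{g})^{\fr{h}}$ centralizes $H\subseteq\bb{H}$, so it acts on $(\pi^{*})^{H}$. It acts through its commutative quotient $\mathbb{D}$, the algebra of invariant differential operators on $G^{d}/K^{d}$. The space $(\pi^{*})^{H}$ is finite dimensional \cite{Ban87}, so it contains a joint eigenvector $\ell\neq0$.

For $v\in V$ put $F_{v}(g)=\ell(\pi(g^{-1})v)$. This function on $G/H$ is $K$-finite and is an eigenfunction of the Casimir operator. It is therefore real analytic, by elliptic regularity.

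By Mostow's decomposition, $(Y,Z)\mapsto e^{Y}e^{Z}K^{d}$ is an analytic diffeomorphism from $i(\fr{k}_{0}\cap\fr{q}_{0})\times(\fr{s}_{0}\cap\fr{q}_{0})$ onto $G^{d}/K^{d}$. Equivalently, $G^{d}/K^{d}\simeq H^{d}\times_{K\cap H}(\fr{s}_{0}\cap\fr{q}_{0})$. Since $\ell$ is $K\cap H$-invariant, the formula
\[
f_{v}(he^{Z}K^{d})=\ell\bigl(\pi(e^{-Z})(h^{-1}v)\bigr),\qquad h\in H^{d},\ Z\in\fr{s}_{0}\cap\fr{q}_{0},
\]
defines an analytic function on $G^{d}/K^{d}$. The map $v\mapsto f_{v}$ is $H^{d}$-equivariant. It is nonzero, because $f_{v}(K^{d})=\ell(v)$ and $V$ is dense in $\pi$.

For $Y\in\fr{k}_{0}\cap\fr{q}_{0}$ we also have $F_{v}(e^{Y}e^{Z})=\ell(\pi(e^{-Z})(e^{-Y}v))$, and the right side is holomorphic in $Y\in\fr{k}\cap\fr{q}$. Thus, near the base point, $F_{v}$ and $f_{v}$ are restrictions of the same holomorphic germ on $\bb{G}/\bb{H}$. It follows that near the base point $v\mapsto f_{v}$ commutes with $\fr{g}$, and the $f_{v}$ are eigenfunctions of $\mathbb{D}$ for a common character. By analyticity, both statements hold on the whole connected manifold $G^{d}/K^{d}$.

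Finally, $\pi$ has moderate growth and $\bb{K}v$ spans a finite dimensional space, so $|f_{v}(e^{Y}e^{Z}K^{d})|\leq ce^{r(|Y|+|Z|)}$. The points $K^{d}$, $e^{Y}K^{d}$, $e^{Y}e^{Z}K^{d}$ form a right triangle with legs $|Y|$ and $|Z|$. In nonpositive curvature each leg is at most the hypotenuse. So $f_{v}$ grows at most exponentially, and we let $\beta(v)$ be its preimage under the Poisson transform of Theorem \ref{poisson}.
\end{proof}

\section{Reduction to a single $\bb{K}$-orbit}

\subsection{Choice of the orbit}

Let $\bb{P}$ be the complexification of $P^{d}$ and put $X=\bb{G}/\bb{P}$. The fixed set of $\sigma_{d}$ on $X$ is $X^{d}=G^{d}/P^{d}$. Let $\Sigma\subseteq X^{d}$ be the union of the supports of all the $\beta(v)$. It is nonempty and $H^{d}$-stable.

Among the $\bb{K}$-orbits that meet $\Sigma$, choose one of maximal dimension and call it $O$. Let $\Omega$ be the union of $O$ and all orbits of larger dimension. Then $\Omega$ is Zariski open, $O$ is closed in $\Omega$, and
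\begin{equation}\label{supp}
\Sigma\cap\Omega\subseteq O^{d}:=O\cap X^{d}.
\end{equation}
The conjugation $\sigma_{d}$ normalizes $\bb{K}$ and fixes a point of $O$, so it preserves $O$. Hence $O^{d}$ is the set of real points of the smooth variety $O$. Since $\fr{h}^{d}$ is a real form of $\fr{k}$, it spans the tangent spaces of $O^{d}$.

By \cite[Theorem 1]{Mat79}, every minimal parabolic subgroup of $G^{d}$ is conjugate under $(H^{d})^{0}$ to one defined by a $\tau$-stable maximal abelian subspace $\fr{a}^{d}\subseteq\fr{g}^{d}\cap\fr{q}$ and a system of positive roots. Choose $x\in\Sigma\cap O$ with a stabilizer of this form, and take $x$ as the base point of $X$ from now on. Then
\[
\bb{P}=\bb{L}\bb{N},\qquad\bb{L}=Z_{\bb{G}}(\fr{a}^{d}),\qquad\fr{l}=\fr{a}^{d}_{\C}\oplus(\fr{l}\cap\fr{h}).
\]
The group $\bb{L}$ is stable under $\theta$, $\sigma$ and $\sigma_{c}$, and its derived group $\bb{L}'$ lies in $\bb{H}$. We extend $\mu$ by zero on $(\fr{l}\cap\fr{h})\oplus\fr{n}$ to a character of $\mathrm{Lie}(\bb{P})$. Put
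\[
K_{L}=K\cap\bb{L},\qquad K_{M}=K_{L}\cap\bb{H}.
\]
The stabilizer $\bb{K}_{x}$ is the $\tau$-fixed group of $\bb{P}\cap\tau\bb{P}=\bb{L}\ltimes(\bb{N}\cap\tau\bb{N})$. It is therefore the semidirect product of the complexification of $K_{L}$ and a unipotent group.

\subsection{The embedding}

Let $\cl{I}\subseteq\cl{O}_{\Omega}$ be the ideal of $O$, and let $\cl{Q}$ be a coherent $\bb{K}$-equivariant $\cl{D}_{\mu}$-module on $\Omega$ supported on $O$. By Kashiwara's equivalence, $\cl{Q}$ is generated and determined by its subsheaf $\cl{Q}^{\cl{I}}$ of sections killed by $\cl{I}$, which is a homogeneous vector bundle on $O$. Taking the fibre of $\cl{Q}^{\cl{I}}$ at $x$ identifies such modules $\cl{Q}$ with the finite dimensional algebraic representations of $\bb{K}_{x}$ on which $\mathrm{Lie}(\bb{K}_{x})$ acts by a certain fixed character.

The unipotent radical of $\bb{K}_{x}$ acts trivially on these representations. So they are completely reducible, and they are determined by their restrictions to $K_{L}$. When the fibre is a character $\xi$ of $K_{L}$, we write $\cl{Q}_{\xi}$ for the module and put
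\[
J(x,\mu,\xi)=\Gamma(\Omega,\cl{Q}_{\xi}).
\]

\begin{thm}\label{step2}
$V$ embeds in $J(x,\mu,\xi)$ for some character $\xi$ of $K_{L}$ that is trivial on $K_{M}$.
\end{thm}

\begin{proof}
The module $\cl{V}=(\cl{D}_{\mu}\otimes_{U(\fr{g})}V)|_{\Omega}$ has finite length, so it has a largest quotient $\cl{Q}$ supported on $O$. This quotient is canonical, hence $\bb{K}$-equivariant. Put $\cl{F}=\cl{Q}^{\cl{I}}$ and let $F$ be the fibre of $\cl{F}$ at $x$. We claim that $F$ has a nonzero $K_{M}$-invariant functional.

Let $\cl{C}$ be the space of germs at $x$ of distribution sections of $\cl{L}_{\mu}$. It is a module over the Zariski stalk $(\cl{D}_{\mu})_{x}$, and $D\otimes v\mapsto D\beta(v)$ defines a homomorphism $b:\cl{V}_{x}\to\cl{C}$. It is nonzero since $x\in\Sigma$. It is equivariant under $K_{M}$, which lies in $H^{d}$ and fixes $x$.

A distribution has locally finite order. By \eqref{supp}, each element of the image of $b$ is therefore killed by a power of $\cl{I}_{x}$. Let $\iota:\operatorname{Spec}\cl{O}_{\Omega,x}\to\Omega$ be the natural map. The image of $\cl{V}$ in $\iota_{*}(\cl{V}_{x}/\ker b)$ is then a quotient of $\cl{V}$ supported on $O$, with stalk $\cl{V}_{x}/\ker b$ at $x$. So $b$ factors through $\cl{Q}_{x}$. As $\cl{F}$ generates $\cl{Q}$, the restriction of $b$ to $\cl{F}_{x}$ is nonzero.

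This restriction takes values in germs killed by $\cl{I}_{x}$. If $t$ denotes coordinates transverse to $O^{d}$, such germs have the form $c\cdot\delta(t)$ with $c$ a distribution on $O^{d}$. Intrinsically, $c$ is a distribution section of the line bundle $\cl{L}'$ obtained by twisting $\cl{L}_{\mu}|_{O^{d}}$ by the densities of the normal bundle. We obtain a nonzero map $b'$ from $\cl{F}_{x}$ to the germs of distribution sections of $\cl{L}'$. It is $\cl{O}_{O,x}$-linear and commutes with $\fr{h}^{d}$ and $K_{M}$.

Let $e_{1},\dots,e_{r}$ be a frame of $\cl{F}$ near $x$, and put $c_{i}=b'(e_{i})$. For $Y\in\fr{h}^{d}$ we have $Ye_{i}=\sum_{j}A_{ij}^{Y}e_{j}$ with regular functions $A_{ij}^{Y}$, and hence
\[
Yc_{i}=\sum_{j}A_{ij}^{Y}c_{j}.
\]
Since $\fr{h}^{d}$ spans $T_{x}O^{d}$, these equations express all first derivatives of $(c_{1},\dots,c_{r})$ linearly in $(c_{1},\dots,c_{r})$. Therefore the $c_{i}$ are smooth, and if they all vanished at $x$ they would vanish near $x$. So $e\mapsto b'(e)(x)$ is a nonzero $K_{M}$-equivariant map from $F$ to the fibre of $\cl{L}'$ at $x$. The compact group $K_{M}\subseteq M^{d}$ acts trivially on the fibre of $\cl{L}_{\mu}$ and on densities. This proves the claim.

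Now $K_{M}\supseteq K\cap\bb{L}'\supseteq[K_{L},K_{L}]$. Thus $K_{L}$ acts on the nonzero space of $K_{M}$-coinvariants of $F$ through the abelian group $K_{L}/K_{M}$. So $F$ has a one-dimensional quotient $\xi$ that is trivial on $K_{M}$, and we get a surjection $\cl{V}\to\cl{Q}_{\xi}$. The resulting $(\fr{g},\bb{K})$-map $V\to J(x,\mu,\xi)$ is nonzero because $V$ generates $\cl{V}$, and it is injective because $V$ is irreducible.
\end{proof}

\section{Proof of the first main theorem -- Theorem \ref{thmA}}

\subsection{A symmetry of $J(x,\mu,\xi)$}

\begin{lem}\label{chev}
Let $\bb{T}\subseteq\bb{L}$ be a maximal torus stable under $\sigma$ and $\tau$. The automorphism $C$ of Theorem \ref{adams} can be chosen to invert $\bb{T}$ and to commute with $\tau$.
\end{lem}

\begin{proof}
We are free to compose $C$ with $\Ad(g)$ for $g\in G$. The torus $\bb{T}$ has countably many proper algebraic subgroups, and each meets $\bb{T}\cap G$ in a null set. So some $t\in\bb{T}\cap G$ generates a Zariski dense subgroup of $\bb{T}$. We may arrange that $C(t)=t^{-1}$, and then $C$ inverts $\bb{T}$.

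The automorphism $C\tau C^{-1}$ is a Cartan involution of $G$. It therefore equals $\Ad(e^{Z})\tau\Ad(e^{-Z})=\Ad(e^{2Z})\tau$ for some $Z\in\fr{s}_{0}$. It agrees with $\tau$ on $\bb{T}$, so $e^{2Z}$, and hence $Z$, centralizes $\bb{T}$. Now $\Ad(e^{-Z})C$ has both properties.
\end{proof}

\begin{thm}\label{step3}
With $\xi$ as in Theorem \ref{step2}, both $V$ and $\tilde{V}^{\theta}$ embed in $J(x,\mu,\xi)$.
\end{thm}

\begin{proof}
Choose $\bb{T}$ and $C$ as in Lemma \ref{chev} and put $\phi=C\theta$. This automorphism preserves $G$ and $K$, and $V^{\phi}\simeq\tilde{V}^{\theta}$ by Theorem \ref{adams}. It suffices to show that $J(x,\mu,\xi)^{\phi}\simeq J(x,\mu,\xi)$. This follows by transport of structure once we check that $\phi$ fixes each of $x$, $\mu$ and $\xi$.

The space $\fr{a}^{d}$ is central in $\fr{l}$, so it lies in $\mathrm{Lie}(\bb{T})$. Both $C$ and $\theta$ act on it by $-1$, so $\phi$ fixes it pointwise. Hence $\phi$ preserves $\bb{L}$ and $\bb{N}$. It therefore acts on $X$, fixes $x$, and preserves $O$ and $\Omega$.

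Since $\bb{T}$ surjects onto $\bb{L}/\bb{L}'$, the automorphism $\phi$ acts on $\bb{L}/\bb{L}'$ by $l\mapsto\theta(l)^{-1}$. On $\fr{l}$ we have $\mu\circ\theta=-\mu$, and so $\mu\circ\phi=\mu$.

Let $k\in K_{L}$, and write $k\in z\bb{L}'$ with $z$ in the connected centre of $\bb{L}$. The elements $z\theta(z)$ form a connected group of $\theta$-fixed points, so
\[
k\,\phi(k)^{-1}\in z\theta(z)\bb{L}'\subseteq\bb{H}.
\]
Thus $k\phi(k)^{-1}\in K_{M}$. As $\xi$ is trivial on $K_{M}$, we get $\xi\circ\phi=\xi$.
\end{proof}

\subsection{The socle of $J(x,\mu,\xi)$}

Choose a Borel subgroup $\bb{B}$ with $\bb{T}\subseteq\bb{B}\subseteq\bb{P}$. Let $\rho_{L}$ be the half sum of the positive roots of $\bb{L}$, and put $\lambda=\mu+\rho_{L}$.

\begin{lem}\label{good}
If $\lambda$ is regular, then $\langle\lambda,\gamma^{\vee}\rangle\notin\{0,-1,-2,\dots\}$ for every positive root $\gamma$.
\end{lem}

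\begin{proof}
For roots of $\bb{L}$ the pairing is $\langle\rho_{L},\gamma^{\vee}\rangle>0$. Let $\gamma$ be a root of $\bb{N}$ and suppose that $\langle\lambda,\gamma^{\vee}\rangle=-j$ with an integer $j\geq0$. Then $c=\langle\mu,\gamma^{\vee}\rangle$ is real, and $c\geq0$ by dominance. Moreover $\langle\rho_{L},\gamma^{\vee}\rangle=-c-j$.

In the dual Lie algebra $\fr{g}^{\vee}$, consider the coroots congruent to $\gamma^{\vee}$ modulo the coroots of $\bb{L}$. Their root spaces span a representation of the dual Levi subalgebra $\fr{l}^{\vee}$. The element $2\rho_{L}$ is the neutral element of a principal $\fr{sl}_{2}$ in $\fr{l}^{\vee}$. It has the eigenvalue $-2c-2j$ on this representation, and hence also the eigenvalue $-2c$. So one of these coroots, $\gamma_{1}^{\vee}$, satisfies $\langle\rho_{L},\gamma_{1}^{\vee}\rangle=-c$. Since $\langle\mu,\gamma_{1}^{\vee}\rangle=c$, we get $\langle\lambda,\gamma_{1}^{\vee}\rangle=0$, a contradiction.
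\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Let $p:\bb{G}/\bb{B}\to X$ be the projection and $j$ the open embedding of $p^{-1}(\Omega)$. Then $\cl{J}=j_{*}p^{*}\cl{Q}_{\xi}$ is an equivariant $\cl{D}_{\lambda}$-module. Since $p$ is a locally trivial fibration with connected projective fibres, $\Gamma(\cl{J})=J(x,\mu,\xi)$.

a) The module $p^{*}\cl{Q}_{\xi}$ corresponds to a twisted connection of rank one on $p^{-1}(O)$, whose components are permuted transitively by $\bb{K}$. So it is irreducible as an equivariant module. Every nonzero equivariant submodule of $\cl{J}$ therefore restricts to all of $p^{*}\cl{Q}_{\xi}$, and any two such submodules have nonzero intersection.

As $V\subseteq\Gamma(\cl{J})$ has regular infinitesimal character, $\lambda$ is regular. By Lemma \ref{good} and Theorem \ref{BB} a), $\Gamma(\cl{J})$ has only one irreducible submodule. Theorem \ref{step3} gives $V\simeq\tilde{V}^{\theta}$. By the Casselman--Wallach theorem, $\tilde{\pi}\simeq\pi^{\theta}$.

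b) The involution $\theta$ is quasi-split exactly when the centralizer $\bb{L}$ of a Cartan subspace of $\fr{q}$ is a torus. In that case $\bb{P}=\bb{B}$, the parameter $\lambda=\mu$ has dominant real part, and $\cl{J}$ is a standard module. The assertion follows from Theorems \ref{step3} and \ref{BB} b).
\end{proof}

\begin{proof}[Proof of Corollary \ref{corA}]
If $C\theta$ is inner over $\C$, it is given by a real point of the adjoint group. Such automorphisms preserve every $L$-packet, so the conjecture holds. The class of $C$ in $\mathrm{Out}(\bb{G})$ is the opposition involution of the Dynkin diagram. By Cartan's classification, $C\theta$ is outer only in the following cases:
\begin{itemize}
\item $\theta$ is inner and $\fr{g}$ has type $A_{n}$ with $n\geq2$, or type $E_{6}$;
\item the pair is $(\fr{so}_{p+q},\fr{so}_{p}\oplus\fr{so}_{q})$ with $p-q\equiv2\pmod4$;
\item the pair is $(\fr{so}_{2n},\fr{gl}_{n})$ with $n$ odd.
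\end{itemize}
The case $\theta=1$ is trivial. The pairs with $|p-q|\leq1$ in type $A$, the orthogonal pairs with $|p-q|=2$, and $(\fr{e}_{6},\fr{sl}_{6}\oplus\fr{sl}_{2})$ are quasi-split, so Theorem \ref{thmA} b) applies to them. The remaining pairs are those listed in the corollary, and for them we apply Theorem \ref{thmA} a).
\end{proof}

\section{On the geometry of $B$-orbits for Galois pairs}

From now on $G$ is a connected complex reductive group, and gothic letters denote Lie algebras over $\R$. Until Section \ref{general}, $\theta$ is a Galois involution. For later use we allow $H$ to be any subgroup of $G$ that contains $(G^{\theta})^{0}$ with finite index. Such an $H$ normalizes $\fr{h}$, and $\fr{g}=\fr{h}\oplus i\fr{h}$, so $\Ad(H)$ commutes with $\theta$. Hence
\begin{equation}\label{central}
h\mapsto h\theta(h)^{-1}\text{ is a homomorphism from }H\text{ to a finite central subgroup of }G.
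\end{equation}
We fix a character $\eta$ of $H/H^{0}$.

For $x=gH$ put $\theta_{x}=\Ad(g)\theta\Ad(g)^{-1}$, and write $S_{x}=S\cap H_{x}$ for a subgroup $S$. There are finitely many $B$-orbits on $G/H$, and each contains a point $x$ with $\theta_{x}(T)=T$, see \cite{Mat79,HW93}. We call such a point \emph{normalized}. We view roots as elements of $\fr{a}^{*}$. For normalized $x$, the involution $\theta_{x}$ acts on $\fr{a}$ and permutes the roots.

\begin{lem}\label{stab}
Let $Q=LN$ be a parabolic subgroup with $\theta_{x}(L)=L$.

a) $Q_{x}=L_{x}\ltimes N_{x}$, the group $N_{x}$ is connected, and $\dim_{\R}Q_{x}=\dim_{\C}(Q\cap\theta_{x}Q)$.

b) $\delta_{Q_{x}}=\delta_{Q}^{1/2}|_{Q_{x}}$.
\end{lem}

\begin{proof}
a) By \eqref{central}, an element of $Q_{x}$ lies in $Q\cap\theta_{x}Q=L\ltimes(N\cap\theta_{x}N)$, and its second component is fixed by $\theta_{x}$. The group $(N\cap\theta_{x}N)^{\theta_{x}}$ is connected, so it lies in $H_{x}$ and equals $N_{x}$. The Lie algebra of $Q_{x}$ is a real form of that of $Q\cap\theta_{x}Q$.

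b) It is enough to compare the two characters at $l\in L_{x}$. Write $\fr{n}=\fr{n}_{1}\oplus\fr{n}_{2}$, where $\fr{n}_{1}=\fr{n}\cap\theta_{x}\fr{n}$, $\fr{n}_{2}=\fr{n}\cap\theta_{x}\bar{\fr{n}}$, and $\bar{\fr{n}}$ is the opposite nilradical. Since $\fr{n}_{1}=\fr{n}_{x}\oplus i\fr{n}_{x}$, the determinant of $\Ad(l)$ on $\fr{n}_{1}$ is the square of its determinant on $\fr{n}_{x}$. The map $\theta_{x}$ commutes with $\Ad(l)$ and carries $\fr{n}_{2}$ to $\bar{\fr{n}}\cap\theta_{x}\fr{n}$, which is dual to $\fr{n}_{2}$. So the determinant on $\fr{n}_{2}$ is $\pm1$.
\end{proof}

The next lemma is the positivity argument of \cite[Section 6]{Gla18}; compare \cite[Appendix B]{FLO12}.

\begin{lem}\label{pos}
Let $\chi$ be dominant and $x$ normalized. Let $\gamma$ be a sum of $k\geq1$ weights of $\fr{a}^{\theta_{x}}$ on $(\fr{g}/(\fr{b}+\fr{h}_{x}))^{*}$. Then $\re d\chi+\gamma\neq0$ on $\fr{a}^{\theta_{x}}$.
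\end{lem}

\begin{proof}
The space $\fr{b}+\fr{h}_{x}$ contains $\fr{b}+\theta_{x}\fr{b}$. So $\gamma$ is the restriction of $\alpha_{1}+\dots+\alpha_{k}$, where all the $\alpha_{i}$ and $\theta_{x}\alpha_{i}$ are positive roots. Put $\gamma'=\frac{1}{2}\sum(\alpha_{i}+\theta_{x}\alpha_{i})\neq0$ and $\nu=\re d\chi|_{\fr{a}}$. Choose an inner product invariant under $\theta_{x}$ and the Weyl group $W$. If $\nu+\gamma'$ vanished on $\fr{a}^{\theta_{x}}$, it would be orthogonal to the $\theta_{x}$-fixed vector $\gamma'$. But $\langle\nu+\gamma',\gamma'\rangle\geq|\gamma'|^{2}>0$.
\end{proof}

A character $\chi$ of $T$ is determined by three elements of $\fr{a}^{*}$, namely $\nu_{1}=\re d\chi|_{\fr{a}}$, $\nu_{2}=\operatorname{Im}d\chi|_{\fr{a}}$ and $\nu_{3}(Y)=-i\,d\chi(iY)$. After conjugating by $W$, we may assume that $\nu_{1}+\epsilon\nu_{2}+\epsilon^{2}\nu_{3}$ is dominant for all small $\epsilon>0$, and then $\chi$ is adapted. The same vector shows that the stabilizer in $W$ of any $\chi$ is generated by the reflections in the roots $\alpha$ with $\chi\circ\alpha^{\vee}=1$.

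For adapted $\chi$ write $P_{\chi}=LN$ with $T\subseteq L$. The stabilizer of $\chi$ is then the Weyl group $W_{L}$, and $\chi$ extends to a character $\chi_{L}$ of $L$.

\begin{defn*}
An orbit $Bx$ is \emph{relevant} if $\chi=\eta_{x}$ on $B_{x}$. Its \emph{type} is the $B$-conjugacy class of the Borel subgroup $\theta_{x}(B)$, which is a Schubert cell. Neither notion depends on the point chosen in the orbit. For adapted $\chi$, we denote by $\cl{R}(\chi,\eta)$ the set of relevant orbits $Bx$ that are open in $P_{\chi}x$.
\end{defn*}

By Lemma \ref{stab} a), orbits of the same type have the same dimension, and $Bx$ is open in $G/H$ if and only if $\theta_{x}(B)$ is opposite to $B$.

\begin{lem}\label{type}
Let $\chi$ be adapted.

a) If $x$ is normalized and $Bx$ is relevant, then $\theta_{x}(L)=L$ and $\chi_{L}\circ\theta_{x}=\chi_{L}^{-1}$.

b) All the orbits in $\cl{R}(\chi,\eta)$ have the same type.
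\end{lem}

\begin{proof}
a) The elements $t\theta_{x}(t)$ with $t\in T$ form a connected subgroup of $B_{x}$, so $\chi$ is trivial on them. Thus $\chi\circ\theta_{x}=\chi^{-1}$, and both statements follow.

b) Let $Bx\in\cl{R}(\chi,\eta)$ with $x$ normalized. By a) and Lemma \ref{stab} a), we have $N\backslash P_{\chi}x=L/L_{x}$. So the orbit of $B\cap L$ through the base point of $L/L_{x}$ is open. This means that $\theta_{x}$ sends the positive roots of $L$ to negative ones.

Let $x'$ be a normalized point of another orbit in $\cl{R}(\chi,\eta)$. The automorphism $\theta_{x}\theta_{x'}$ is inner and preserves $T$, so it acts on $T$ by some $w\in W$. Since $w$ fixes $\chi$, it lies in $W_{L}$. Since it preserves the positive roots of $L$, it is trivial. Hence $\theta_{x}(B)=\theta_{x'}(B)$.
\end{proof}

\section{Upper and lower bounds for principal series}

Put $m(\chi,\eta)=\dim\Hom_{H}(I(\chi),\eta)$.

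\subsection{The trivial character}

When $\chi=\eta=1$ every orbit is relevant, and counting orbits gives only $|B\backslash G/H|$. We use the spherical vector instead.

\begin{prop}\label{base}
$m(1,\eta)$ is at most the number of open orbits $Bx$ with $\eta_{x}|_{B_{x}}=1$.
\end{prop}

\begin{proof}
Choose a $\theta$-stable maximal compact subgroup $K$ of $G$. Put $\fr{p}=i\fr{k}$ and $K_{H}=K\cap H$. By \eqref{central} and the uniqueness of the Cartan decomposition, $H=K_{H}\exp(\fr{p}\cap\fr{h})$. Also $\fr{p}=(\fr{p}\cap\fr{h})\oplus i\fr{k}_{H}$.

Let $\fr{c}\subseteq i\fr{k}_{H}$ be a maximal abelian subspace. The centralizer of $i\fr{c}$ in $\fr{h}$ is a fundamental Cartan subalgebra, so $\fr{c}$ contains a regular element $y$ of $\fr{g}$. The statement does not depend on the choice of $T\subseteq B$, so we may take $T=Z_{G}(\fr{c})$. Then $T$ is $\theta$-stable, $\fr{a}\subseteq\fr{p}$ and $\fr{c}=\fr{a}^{-\theta}$. Let $W_{1}$ be the centralizer of $\theta$ in $W$. The group $N_{1}=N_{K_{H}}(\fr{c})$ maps to $W_{1}$ with kernel $T\cap K_{H}$. Denote its image by $W_{H}$.

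\emph{Reduction to invariant theory.} Unitary principal series of complex groups are irreducible. So the Harish-Chandra module $V$ of $I(1)$ is generated by its $K$-fixed vector $v$, which is unique up to a scalar. Filter $V$ by the spaces $U_{n}(\fr{g}_{\C})v$. The symmetrization of an element of $\Sym(\fr{p}_{\C})^{K}$ acts on $v$ by a scalar. Hence $\operatorname{gr}V$ is a quotient of $\Sym(\fr{p}_{\C})$ by an ideal containing all homogeneous $K$-invariants of positive degree.

Identify $\fr{p}$ with its dual by an inner product invariant under $K$ and $\theta$. It follows that the $K_{H}$-module $V/\fr{h}V$ is isomorphic to a quotient of
\[
R=\C[i\fr{k}_{H}]\big/\bigl(\text{restrictions of }\C[\fr{p}]_{+}^{K}\bigr),
\]
where $+$ means vanishing at the origin. Put $R_{1}=\C[\fr{c}]/(\text{restrictions of }\C[\fr{a}]_{+}^{W})$, and let $W_{0}$ be the Weyl group of $K_{H}^{0}$. Chevalley's restriction theorem for $K$ and for $K_{H}^{0}$, together with averaging, gives $R^{K_{H}^{0}}\simeq R_{1}^{W_{0}}$, compatibly with $N_{1}$. So $m(1,\eta)$ is at most the multiplicity of $\eta|_{N_{1}}$ in $R_{1}$.

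\emph{$R_{1}$ is the regular representation of $W_{1}$.} This is a case of Springer's theory \cite{Spr74}, and we recall the argument. Choose homogeneous basic invariants $p_{i}$ of $W$ that are eigenvectors of the involution $-\theta$ of $\fr{a}$. The odd ones vanish on $\fr{c}$. The differentials $dp_{i}(y)$ form a basis of eigenvectors in $\fr{a}_{\C}^{*}$, so those of the even $p_{i}$ restrict to a basis of $\fr{c}_{\C}^{*}$.

The even $p_{i}$ have no common zero in $\fr{c}_{\C}$ other than the origin. They therefore define a finite flat $W_{1}$-invariant map $\fr{c}_{\C}\to\C^{\dim\fr{c}}$, whose fibre over $0$ is $\operatorname{Spec}R_{1}$. Its fibre through $y$ is reduced and equals $Wy\cap\fr{c}_{\C}=W_{1}y$, a free orbit. By flatness the two fibres carry isomorphic representations of $W_{1}$.

We conclude that $m(1,\eta)=0$ unless $\eta$ is trivial on $T\cap K_{H}$, and that in this case $m(1,\eta)\leq[W_{1}:W_{H}]$.

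\emph{Counting open orbits.} Assume that $\eta$ is trivial on $T\cap K_{H}$. For $w\in W_{1}$, let $B_{w}\supseteq T$ be the Borel subgroup whose roots are positive on $wy$. It is opposite to $\theta(B_{w})$. So its $H$-conjugacy class is open, and
\[
B_{w}\cap H=T\cap H=(T\cap K_{H})\exp(\fr{a}^{\theta}),
\]
on which $\eta$ is trivial. If $h\in H$ conjugates $B_{w}$ to $B_{w'}$, then it normalizes $T=B_{w}\cap\theta B_{w}$. Its $K$-component then lies in $N_{1}$ and its other component in $T$, so $w'\in W_{H}w$. Conjugacy classes of Borel subgroups under $H$ correspond to $B$-orbits on $G/H$. We have thus found $[W_{1}:W_{H}]$ distinct orbits of the required kind.
\end{proof}

\subsection{Reduction to a Levi subgroup}

\begin{prop}\label{upper}
If $\chi$ is adapted, then $m(\chi,\eta)\leq|\cl{R}(\chi,\eta)|$.
\end{prop}

\begin{proof}
Write $I(\chi)=\cl{S}(M,E)$, where $M=B\backslash G$, and put $P=P_{\chi}$. Stratify $M$ by the submanifolds $Y=B\backslash PgH$. Proposition \ref{tools} a) gives
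\[
m(\chi,\eta)\leq\sum_{Y}\sum_{k\geq0}d_{k}(Y),\qquad d_{k}(Y)=\dim\Hom_{H}\bigl(\cl{S}(Y,E\otimes\Sym^{k}CN_{Y}^{M}),\eta\bigr).
\]

Suppose that $d_{k}(Y)\neq0$. Stratify $Y$ by its $H$-orbits and apply both parts of Proposition \ref{tools}. By Lemma \ref{stab} b) the modular characters cancel. We obtain an orbit $Y'=B\backslash BgH\subseteq Y$, with $x=gH$ normalized, and an integer $j\geq0$ such that
\[
\Hom_{B_{x}}\bigl(\chi\otimes\Sym^{k}CN_{Y}^{M}\otimes\Sym^{j}CN_{Y'}^{Y},\ \eta_{x}\bigr)\neq0.
\]
Here the conormal spaces are taken at $Bg$. They are respectively a submodule and a quotient of the complexification of $(\fr{g}/(\fr{b}+\fr{h}_{x}))^{*}$. Since $\eta_{x}$ is trivial on $\exp(\fr{a}^{\theta_{x}})$, Lemma \ref{pos} forces $j=k=0$. In particular $Bx$ is relevant.

By Lemma \ref{type} a), $L$ is $\theta_{x}$-stable and $\eta'=\eta_{x}\chi_{L}^{-1}$ is a character of $L_{x}/L_{x}^{0}$. Now apply Frobenius descent to $Y\to P\backslash PgH$. The sections of $E$ over the fibre form the $P$-module $\delta_{P}^{1/2}\chi_{L}\otimes\Ind_{B\cap L}^{L}(1)$. Lemma \ref{stab}, applied to $P$, gives
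\[
d_{0}(Y)=\dim\Hom_{L_{x}}\bigl(\Ind_{B\cap L}^{L}(1),\eta'\bigr).
\]
By Proposition \ref{base} for $(L,L_{x})$, this is at most the number of open $(B\cap L)$-orbits on $L/L_{x}$ on whose stabilizers the conjugates of $\eta'$ are trivial. By Lemma \ref{stab} a), the bijection
\[
(B\cap L)\backslash L/L_{x}\simeq B\backslash P/P_{x}
\]
takes these orbits to the members of $\cl{R}(\chi,\eta)$ contained in $Px$. Summing over $Y$ finishes the proof.
\end{proof}

\subsection{Construction of functionals}

\begin{prop}\label{lower}
For any character $\chi$ and any Schubert cell $\cl{C}$, the multiplicity $m(\chi,\eta)$ is at least the number of relevant orbits of type $\cl{C}$.
\end{prop}

\begin{proof}
Let $F$ be an irreducible holomorphic representation of $G$ with regular highest weight. Let $v_{0}$ span the line in $F$ stabilized by $\theta(B)$, and put $u(g)=g\theta(g)^{-1}v_{0}$. The stabilizer of the line through $u(g)$ is $\theta_{gH}(B)$. The $T$-fixed point of $\cl{C}$ stabilizes an extremal weight line $F_{\kappa}$. Let $u_{\kappa}(g)$ be the coordinate of $u(g)$ along $F_{\kappa}$ in the weight decomposition, and put $p(g)=|u_{\kappa}(g)|^{2}$. This is a polynomial on the real variety $G$.

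Consider the closed set $\cl{Y}=\{g:\theta_{gH}(B)\in\overline{\cl{C}}\}$. For $g\in\cl{Y}$, the vector $u(g)$ lies in the $B$-module generated by $F_{\kappa}$. On this module the $\kappa$-coordinate is a $B$-eigenfunctional. Together with \eqref{central}, this gives a positive character $\psi$ of $B$ such that
\[
p(bgh)=\psi(b)p(g),\qquad b\in B,\ g\in\cl{Y},\ h\in H.
\]
Evaluating at the $T$-fixed points of $\overline{\cl{C}}$, we see that $\cl{Y}\cap\{p>0\}$ is the union of the double cosets of type $\cl{C}$. These all have the same dimension, so each of them is closed in $\{p>0\}$.

For $\varphi\in\cl{S}(G)$ put $f_{\varphi}(g)=\int_{B}\varphi(bg)(\chi\delta_{B}^{1/2})(b)^{-1}\,db$, with a right Haar measure. The map $\varphi\mapsto f_{\varphi}$ identifies $\Hom_{H}(I(\chi),\eta)$ with the space $D(\chi)$ of tempered distributions on $G$ having the corresponding equivariance under $B\times H$, see \cite[Lemma 2.9]{GSS15}.

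Let $Bg_{1}H,\dots,Bg_{r}H$ be the relevant double cosets of type $\cl{C}$, and put $x_{i}=g_{i}H$. By relevance and Lemma \ref{stab} b), the formula
\[
m_{i}(\varphi)=\int_{B_{x_{i}}\backslash H_{x_{i}}}f_{\varphi}(hg_{i})\,\eta_{x_{i}}(h)^{-1}\,dh
\]
defines a nonzero equivariant measure on $Bg_{i}H$. It has moderate growth, and $p$ vanishes on the boundary of $Bg_{i}H$. By the \L{}ojasiewicz inequality, $p^{s}m_{i}$ is therefore a tempered measure on $G$ for $\re s\gg0$. It lies in $D(\chi\psi^{-s})$. It is holonomic, since the complexification of $B\times H^{0}$ has finitely many orbits on that of $G$. By Theorem \ref{bernstein} we get meromorphic families $\zeta_{i}(s)\in D(\chi\psi^{-s})$.

For $\re s\gg0$ the $\zeta_{i}(s)$ are nonzero measures carried by disjoint sets. So there are test functions $\varphi_{j}$ with $\Delta(s)=\det(\zeta_{i}(s)(\varphi_{j}))\not\equiv0$. Multiplying by powers of $s$, we may assume that all the $\zeta_{i}$ are holomorphic at $0$. If there is a relation $\sum c_{i}\zeta_{i}(0)=0$ with $c_{k}\neq0$, replace $\zeta_{k}$ by $s^{-1}\sum c_{i}\zeta_{i}$. This preserves holomorphy at $0$ and equivariance, and it lowers the order of $\Delta$ at $0$ by one. After finitely many steps, $\zeta_{1}(0),\dots,\zeta_{r}(0)$ are linearly independent elements of $D(\chi)$.
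\end{proof}

\section{Proof of the multiplicity theorems -- Theorems \ref{thmB} and \ref{thmC}}

\subsection{Galois involutions}

Let $n(H)$ be the number of open $B$-orbits on $G/H$. The following statement contains Theorem \ref{thmC}.

\begin{thm}\label{galois}
Let $H$ and $\eta$ be as in Section 6.

a) For adapted $\chi$ we have $m(\chi,\eta)=|\cl{R}(\chi,\eta)|$.

b) For irreducible $\pi$ we have $\dim\Hom_{H}(\pi,\eta)\leq n(H)$, with equality for $\pi=I(1)$ and $\eta=1$.
\end{thm}

\begin{proof}
a) One inequality is Proposition \ref{upper}. The other follows from Lemma \ref{type} b) and Proposition \ref{lower}.

b) For $\chi=1$ we have $P_{\chi}=G$, so a) gives $m(1,1)=n(H)$. For $\chi=\eta=1$ every orbit is relevant. Proposition \ref{lower} thus shows that there are at most $n(H)$ orbits of any given type. By a) and Lemma \ref{type} b), it follows that $m(\chi,\eta)\leq n(H)$ for every adapted $\chi$.

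By the Langlands--Zhelobenko classification, $\pi$ determines a $W$-orbit of characters, and it is a quotient of $I(\chi)$ for every dominant $\chi$ in this orbit (see \cite[Theorem 3.1 and Corollary 3.4]{Gla18}). Choosing $\chi$ adapted, we get $\dim\Hom_{H}(\pi,\eta)\leq m(\chi,\eta)\leq n(H)$.
\end{proof}

\subsection{Arbitrary involutions}\label{general}

We use the following result, stated in this form in \cite[Corollary 1.2]{Ge26}. See also \cite[Corollary 1.2]{LXY26}.

\begin{thm}[Li--Xiao--Yu, Ge]\label{hol}
If $\theta$ is a complex algebraic involution of a connected complex reductive group $G_{1}$, then $\dim(\pi_{1}^{*})^{G_{1}^{\theta}}\leq1$ for every irreducible representation $\pi_{1}$ of $G_{1}$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thmB}]
The involution $\theta$ permutes the simple ideals of $\fr{g}$, and on each of them it is either complex linear or conjugate linear. So $\theta$ lifts to a finite central cover $Z\times G_{1}\times G_{2}$ of $G$, preserving each factor. Here $Z$ is the connected centre, $G_{1}$ and $G_{2}$ are simply connected, and $\theta$ is holomorphic on $G_{1}$ and Galois on $G_{2}$. By Steinberg's theorem $G_{1}^{\theta}$ is connected.

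Let $\widehat{H}$ be the preimage of $H$. It contains and normalizes both $G_{1}^{\theta}$ and $(G_{2}^{\theta})^{0}$. Its projection $H_{2}\subseteq G_{2}$ contains $(G_{2}^{\theta})^{0}$ with finite index. The group $G_{1}^{\theta}$ has exactly one open orbit on the flag variety of $G_{1}$. Hence the number of open $B$-orbits on $G/H$ is $n(H_{2})$.

Let $\pi$ be irreducible and distinguished. Write its pullback as $\pi_{1}\widehat{\otimes}\pi_{2}$, with $\pi_{1}$ an irreducible representation of $Z\times G_{1}$ and $\pi_{2}$ one of $G_{2}$. By Theorem \ref{hol}, the space $(\pi_{1}^{*})^{G_{1}^{\theta}}$ is a line $\C\ell_{1}$. Every $G_{1}^{\theta}$-invariant functional on $\pi$ therefore has the form $\ell_{1}\otimes\ell_{2}$ with $\ell_{2}\in\pi_{2}^{*}$.

The group $\widehat{H}$ acts on $\ell_{1}$ by a character $\varepsilon$, which is trivial on $(G_{2}^{\theta})^{0}$. The functional $\ell_{1}\otimes\ell_{2}$ is $\widehat{H}$-invariant exactly when $\widehat{H}$ acts on $\ell_{2}$ by $\varepsilon^{-1}$. As such an $\ell_{2}\neq0$ exists, $\varepsilon$ factors through $H_{2}$. Thus $(\pi^{*})^{H}\simeq\Hom_{H_{2}}(\pi_{2},\eta)$ for a character $\eta$ of $H_{2}/H_{2}^{0}$. By Theorem \ref{galois} b), its dimension is at most $n(H_{2})$.

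Finally, the representation $I(1)$ of $G_{2}$ factors through the adjoint group of $G_{2}$, which is a quotient of $G$. It defines an irreducible representation of $G$ with multiplicity exactly $n(H_{2})$.
\end{proof}

\appendix

\section{Standard modules and $L$-packets}\label{app}

We explain how Theorem \ref{BB} b) follows from the literature. The duality theorem of \cite{HMSW87} identifies $\Gamma(\cl{J})$ with the dual of a module cohomologically induced from a Borel subalgebra. Such modules are compared with parabolically induced ones in \cite[Chapter XI]{KV95}. Together these results give the following.

\begin{thm}\label{compare}
Let $\cl{J}$ be a standard $\cl{D}_{\lambda}$-module, where $\re\lambda$ is dominant. Then $\Gamma(\cl{J})$ is either zero or the Harish-Chandra module of $\Ind_{MAN}^{G}(\delta\otimes e^{\nu})$. Here $MAN$ is a cuspidal parabolic subgroup, $\delta$ is a discrete series or limit of discrete series representation of $M$, and $\re\langle\nu,\alpha\rangle\leq0$ for all roots $\alpha$ of $A$ in $N$.
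\end{thm}

\begin{proof}[Proof of Theorem \ref{BB} b)]
We may assume that $\Gamma(\cl{J})\neq0$. The representation $\delta$ of Theorem \ref{compare} is irreducible and tempered \cite{KZ82}, so it is a direct summand of a representation unitarily induced from a discrete series. By induction in stages, $\Gamma(\cl{J})$ is a direct summand of the Harish-Chandra module of some $\Ind_{M'A'N'}^{G}(\delta'\otimes e^{\nu'})$, where $\delta'$ is a discrete series and $\re\nu'$ lies in the closed negative chamber.

Let $L_{1}$ be the centralizer of $\re\nu'$. Inducing $\delta'\otimes e^{\nu'}$ to $L_{1}$ gives a finite direct sum of irreducible essentially tempered representations $\sigma_{i}$, with strictly negative exponent. The representation of $G$ induced from $\sigma_{i}$ has a unique irreducible submodule, its Langlands submodule. Every irreducible submodule of $\Gamma(\cl{J})$ is isomorphic to one of these. By the construction of $L$-packets in \cite{Lan73}, they all belong to the packet whose parameter comes from that of $\delta'\otimes e^{\nu'}$.
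\end{proof}

\begin{thebibliography}{KKMOOT}

\bibitem[Ada14]{Ada14} J. Adams, \emph{The real Chevalley involution}, Compos. Math. 150 (2014).

\bibitem[AV16]{AV16} J. Adams and D. Vogan, \emph{Contragredient representations and characterizing the local Langlands correspondence}, Amer. J. Math. 138 (2016).

\bibitem[AG09]{AG09} A. Aizenbud and D. Gourevitch, \emph{Generalized Harish-Chandra descent, Gelfand pairs, and an Archimedean analog of Jacquet--Rallis's theorem}, Duke Math. J. 149 (2009).

\bibitem[AGM16]{AGM16} A. Aizenbud, D. Gourevitch and A. Minchenko, \emph{Holonomicity of relative characters and applications to multiplicity bounds for spherical pairs}, Selecta Math. 22 (2016).

\bibitem[ALMSY]{ALMSY} U. K. Anandavardhanan, H. Lu, N. Matringe, V. S\'echerre and C. Yang, \emph{The sign of linear periods}, with an appendix by M. Suzuki and H. Tamori, arXiv:2402.12106.

\bibitem[Ban87]{Ban87} E. van den Ban, \emph{Invariant differential operators on a semisimple symmetric space and finite multiplicities in a Plancherel formula}, Ark. Mat. 25 (1987).

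\bibitem[BS87]{BS87} E. van den Ban and H. Schlichtkrull, \emph{Asymptotic expansions and boundary values of eigenfunctions on Riemannian symmetric spaces}, J. Reine Angew. Math. 380 (1987).

\bibitem[BB81]{BB81} A. Beilinson and J. Bernstein, \emph{Localisation de $\fr{g}$-modules}, C. R. Acad. Sci. Paris 292 (1981).

\bibitem[Ber72]{Ber72} J. Bernstein, \emph{The analytic continuation of generalized functions with respect to a parameter}, Funct. Anal. Appl. 6 (1972).

\bibitem[Bie90]{Bie90} F. Bien, \emph{$\cl{D}$-modules and spherical representations}, Mathematical Notes 39, Princeton University Press, 1990.

\bibitem[CS21]{CS21} Y. Chen and B. Sun, \emph{Schwartz homologies of representations of almost linear Nash groups}, J. Funct. Anal. 280 (2021).

\bibitem[Dag26]{Dag26} S. Dagan, \emph{Lusztig families of distinguished representations for symmetric spaces}, arXiv:2611.35825.

\bibitem[FLO12]{FLO12} B. Feigon, E. Lapid and O. Offen, \emph{On representations distinguished by unitary groups}, with Appendix B by A. Aizenbud and E. Lapid, Publ. Math. IH\'ES 115 (2012).

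\bibitem[FJ80]{FJ80} M. Flensted-Jensen, \emph{Discrete series for semisimple symmetric spaces}, Ann. of Math. 111 (1980).

\bibitem[Ge26]{Ge26} Y. Ge, \emph{Multiplicity one and van Dijk's conjecture for connected complex symmetric spaces}, arXiv:2610.14540.

\bibitem[Gla18]{Gla18} I. Glazer, \emph{Representations of reductive groups distinguished by symmetric subgroups}, Math. Z. 289 (2018); arXiv:1609.00247.

\bibitem[GSS15]{GSS15} D. Gourevitch, S. Sahi and E. Sayag, \emph{Invariant functionals on Speh representations}, Transform. Groups 20 (2015).

\bibitem[HMSW87]{HMSW87} H. Hecht, D. Mili\v{c}i\'c, W. Schmid and J. Wolf, \emph{Localization and standard modules for real semisimple Lie groups I: The duality theorem}, Invent. Math. 90 (1987).

\bibitem[HW93]{HW93} A. Helminck and S. Wang, \emph{On rationality properties of involutions of reductive groups}, Adv. Math. 99 (1993).

\bibitem[KKMOOT]{KKMOOT} M. Kashiwara, A. Kowata, K. Minemura, K. Okamoto, T. Oshima and M. Tanaka, \emph{Eigenfunctions of invariant differential operators on a symmetric space}, Ann. of Math. 107 (1978).

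\bibitem[KV95]{KV95} A. Knapp and D. Vogan, \emph{Cohomological induction and unitary representations}, Princeton University Press, 1995.

\bibitem[KZ82]{KZ82} A. Knapp and G. Zuckerman, \emph{Classification of irreducible tempered representations of semisimple groups}, Ann. of Math. 116 (1982).

\bibitem[KO13]{KO13} T. Kobayashi and T. Oshima, \emph{Finite multiplicity theorems for induction and restriction}, Adv. Math. 248 (2013).

\bibitem[KS16]{KS16} B. Kr\"otz and H. Schlichtkrull, \emph{Multiplicity bounds and the subrepresentation theorem for real spherical spaces}, Trans. Amer. Math. Soc. 368 (2016).

\bibitem[Lan73]{Lan73} R. Langlands, \emph{On the classification of irreducible representations of real algebraic groups} (1973), in Math. Surveys Monogr. 31, Amer. Math. Soc., 1989.

\bibitem[LXY26]{LXY26} Y. Li, J. Xiao and J. Yu, \emph{Regularity of complex symmetric pairs}, arXiv:2608.18928, revised version of October 2026.

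\bibitem[Mat79]{Mat79} T. Matsuki, \emph{The orbits of affine symmetric spaces under the action of minimal parabolic subgroups}, J. Math. Soc. Japan 31 (1979).

\bibitem[OM84]{OM84} T. Oshima and T. Matsuki, \emph{A description of discrete series for semisimple symmetric spaces}, Adv. Stud. Pure Math. 4 (1984).

\bibitem[OS80]{OS80} T. Oshima and J. Sekiguchi, \emph{Eigenspaces of invariant differential operators on an affine symmetric space}, Invent. Math. 57 (1980).

\bibitem[PWZ]{PWZ} B. Pattanayak, K. Wu and H. Zhang, \emph{Classification of $\GL_{n}(\C)$-representations distinguished by $\GL_{n}(\R)$}, arXiv:2501.14449.

\bibitem[Pra]{Pra} D. Prasad, \emph{A `relative' local Langlands correspondence}, arXiv:1512.04347.

\bibitem[Spr74]{Spr74} T. Springer, \emph{Regular elements of finite reflection groups}, Invent. Math. 25 (1974).

\bibitem[Zha20]{Zha20} C. Zhang, \emph{Distinguished regular supercuspidal representations}, Math. Ann. 376 (2020).

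\end{thebibliography}

\end{document}
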